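# Large-data global classical solutions of the conservative nonlinear Fokker–Planck equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially inhomogeneous Fokker–Planck equation whose drift and diffusion are the local velocity and temperature of the solution. In every dimension we construct global classical solutions with no smallness assumption. For every bounded collision frequency, including the constant one, we prove existence and uniqueness for an open dense set of nonnegative data in a weighted $L^\infty$ space. For frequencies such as $\rho/(1+\rho)$, existence holds for all nonzero continuous nonnegative data in that space, vacuum included. For the local alignment model we obtain global smooth solutions for all nonzero data below a Maxwellian.

## 1. Introduction

For $f(t,x,v)\ge0$, with $x\in\mathbb T^d$ and $v\in\mathbb R^d$, set
$$\rho_f=\int f\,dv,\qquad \rho_fu_f=\int vf\,dv,\qquad d\rho_fT_f=\int|v-u_f|^2f\,dv .$$
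We consider
$$\partial_tf+v\cdot\nabla_xf=\nu(\rho_f,T_f)\,\nabla_v\cdot\big(T_f\nabla_vf+(v-u_f)f\big),\tag{FP}$$
where $\nu:(0,\infty)^2\to(0,\infty)$ is locally Lipschitz. This is a standard model of the Landau equation [19], known in plasma physics as the Lenard–Bernstein or Dougherty model. It conserves mass, momentum and energy, and it has an H-theorem. Its isothermal version is the local alignment model
$$\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot\big(\nabla_vf+(v-u_f)f\big).\tag{LA}$$

### Previous results

For large data, global *weak* solutions of (FP) were constructed by Carlen–Gangbo [3] and Choi–Hwang–Yoo [5] when $\nu\equiv1$. Choi–Song [6] treated bounded $\nu$ in bounded domains. Global classical solutions are known near a Maxwellian (Liao–Yang [15]), and Song [18] treats data close to a homogeneous radial state.

For (LA), weak solutions are due to Karper–Mellet–Trivisa [14], and classical solutions near a Maxwellian to Choi [4]. Shvydkoy's large-data theory [17] concerns spatially averaged alignment forces.

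Large-data regularity is known for the toy operator $\rho_f^\alpha\nabla_v\cdot(\nabla_vf+vf)$, in which $u$ and $T$ are frozen (Imbert–Mouhot [12], Anceschi–Zhu [1]). It is also known for the Landau–Fermi–Dirac equation (Golding–Henderson [8]). In both, the coefficients stay bounded at vacuum.

To my knowledge, large-data global regularity and uniqueness were open for (FP), for every $\nu$, and for (LA).

### Results

Let $\langle v\rangle=(1+|v|^2)^{1/2}$ and $L^\infty_q=\{f_0:\langle v\rangle^qf_0\in L^\infty(\mathbb T^d\times\mathbb R^d)\}$. Put $\sigma=0$ if $\nu$ is constant, and for (LA). Put $\sigma=1$ otherwise. Throughout,
$$q>d+2+\sigma .$$
For constant $\nu$, this says exactly that $\langle v\rangle^{-q}$ has finite energy.

We use three definitions.

- A *classical solution* has $f,\nabla_vf,\nabla_v^2f,(\partial_t+v\cdot\nabla_x)f$ continuous and $\rho_f>0$ for $t>0$. It solves the equation pointwise, and $f(t)\to f_0$ in distributions as $t\to0$.
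- A *non-vacuum solution* on $[0,t_1]$ is a distributional solution of the Cauchy problem with $0\le f\le C\langle v\rangle^{-q}$, $\operatorname{ess\,inf}\rho_f>0$, and $\nabla_vf\in L^2((0,t_1)\times\mathbb T^d\times B_K)$ for all $K$.
- A point $x_0$ is *occupied* if $f_0\ge\delta$ a.e. on $B_r(x_0)\times B_r(v_0)$ for some $v_0$ and some $r,\delta>0$. For continuous $f_0\ge0$, this means $\rho_{f_0}(x_0)>0$.

**Theorem 1.** *Let $0\le f_0\in L^\infty_q$. Assume that for some $N>0$ one of the following holds.*

**(a)** *$\nu\le N$, and $f_0\ge\lambda|v|^{-q}$ for $|v|\ge R$, for some $\lambda,R>0$.*

**(b)** *$\nu(\rho,T)\le N\min(1,\rho^{2/(q-d)})$, and some point is occupied.*

*Then (FP) has a global classical solution $f\in L^\infty_{\rm loc}([0,\infty);L^\infty_q)$ that conserves mass, momentum and energy. Moreover:*

1. *In case (a), $\rho_f+\rho_f^{-1}+T_f+T_f^{-1}+|u_f|\le\exp(Ce^{Ct})$.*
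2. *In case (a), and in case (b) if every point is occupied, $f$ is the unique non-vacuum solution on each interval $[0,t_1]$.*
3. *If $\nu$ is constant, then $f$ is $C^\infty$ in $(x,v)$, and each $(x,v)$-derivative is $O(\langle v\rangle^{-q})$, locally uniformly in $t>0$. In case (b), if $\nu$ is smooth and $f_0\in L^\infty_p$ for all $p$, then $f$ is $C^\infty$ in $(t,x,v)$ for $t>0$.*

Case (a) includes $\nu\equiv1$. It covers all data with $\operatorname{ess\,inf}\langle v\rangle^qf_0>0$, an **open and dense** subset of the nonnegative cone of $L^\infty_q$. Case (b) includes $\nu=\rho/(1+\rho)$. It allows Gaussian tails, compact support and vacuum.

**Corollary 2.** *Let $\nu=\rho^\alpha$ with $0<\alpha\le1$, and assume also $q\ge d+2/\alpha$. Let $0\le f_0\in L^\infty_q$ be continuous with $\rho_{f_0}>0$. Then (FP) has a unique maximal non-vacuum solution on some interval $[0,t^*)$, and it is classical. If $t^*<\infty$, then $\sup_{t<t^*}\|\rho_f(t)\|_\infty=\infty$.*

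**Theorem 3.** *Let $f_0\not\equiv0$ be measurable with $0\le f_0\le\Lambda e^{-\theta|v|^2}$, where $\theta>0$. Then (LA) has a global classical solution that is $C^\infty$ for $t>0$. On each interval $(0,t_1]$,*
$$|u_f|\le Ct^{-3/2},\qquad \rho_f\ge e^{-C/t^3}.$$
*If also $f_0\ge\lambda e^{-\Theta|v|^2}$ for some $\lambda,\Theta>0$, the solution can be taken non-vacuum, and it is unique in that class.*

I do not treat (FP) with $\nu\equiv1$ and data lacking the tail lower bound. I also do not exclude blow-up for unbounded $\nu$.

### Method

The starting point is the idea of Anceschi and Zhu [1]. Barriers and Harnack chains make the solution generate its own ellipticity, after which linear hypoelliptic theory applies. Their spreading argument builds on Henderson–Snelson–Tarfulea [11].

In [1], a fixed Maxwellian is a barrier. This fails for (FP), where a large temperature fattens the tail and a fat tail raises the temperature. The new ingredient is a family of barriers with a moving velocity scale $\sqrt{S(t)}$, built from
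$$|v|^{-q}\big(1\pm S/|v|^2\big)\quad\text{and}\quad e^{-|v|^2/S}.$$
They show that the feedback is only logarithmically superlinear, $\dot S\lesssim S\log S$, so it cannot blow up. Polynomial upper barriers for Landau equations appear in [8, 9].

For uniqueness, we replace the Hölder hypothesis on the data used in [1] by a short-time averaging estimate.

## 2. Linear tools

For coefficients $a>0$, $n>0$ and $b\in\mathbb R^d$ depending on $(t,x)$, write
$$\mathcal A=a\Delta_v+(nv-b)\cdot\nabla_v,\qquad \mathcal L=\partial_t+v\cdot\nabla_x-\mathcal A-dn .$$
Equation (FP) is $\mathcal Lf=0$ with $(a,n,b)=\mathsf C[f]:=(\nu T_f,\nu,\nu u_f)$. For (LA), we set $\mathsf C[f]:=(1,1,u_f)$.

At least half of the local mass lies in $|v-u_f|^2\le2dT_f$. Hence $\rho_f\le C\|f\|_\infty T_f^{d/2}$, as in [16]. It follows that if
$$0\le f\le M\langle v\rangle^{-q},\qquad\rho_f\ge1/M,\tag{2.1}$$
then the moments $\int(1,v,|v|^2)f\,dv$ lie in a compact set on which $\rho,T>0$. On that set $\mathsf C[f]$ is a bounded Lipschitz function of the moments, and its first component is bounded below by a positive constant.

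Fix a cutoff $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$, and put $\chi_K=\chi(\cdot/K)$.

**Solvability.** Let the coefficients be smooth on $[0,t_1]\times\mathbb T^d$. The comparison principle holds for bounded sub- and supersolutions, since $e^{Ct}\langle v\rangle^2$ is a strict supersolution.

For a smooth datum whose derivatives are all $O(\langle v\rangle^{-q})$, the equation $\mathcal Lf=0$ has a unique bounded solution, continuous up to $t=0$ and smooth for $t>0$. To obtain it, replace $nv$ by $nv\chi_K$ and use the Feynman–Kac formula. Comparison gives $|f_K-f_0|\le Ct$ uniformly in $K$. A weak-* limit solves the equation, and it is smooth by Hörmander's theorem.

**Interior estimates.** Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. Let $g(s,y,\xi)$ be a smooth solution in $Q_1$ of
$$\partial_sg+\xi\cdot\nabla_yg=a(s,y)\Delta_\xi g+B\cdot\nabla_\xi g+cg+P,\tag{2.2}$$
with $M^{-1}\le a\le M$ and $|B|,|c|\le M$. We use three known estimates, whose constants depend only on $d$, $M$ and $\beta$.

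**(D)** [10, Hölder estimate]. If $c=0$, then for some $\beta=\beta(d,M)\in(0,1/3)$,
$$\|g\|_{C^\beta(Q_{1/2})}\le C\big(\|g\|_{L^2(Q_1)}+\|P\|_{L^\infty(Q_1)}\big).$$

**(H)** [10, Harnack inequality]. If $g\ge0$ and $P=0$, then $g(-s_0,0,0)\le Cg(0,0,0)$ for some $s_0=s_0(d,M)\in(0,1)$.

The result in [10] has $c=0$. The general case follows by applying it in dimension $d+1$ to $(2+\xi_{d+1})g$, which turns $c$ into a bounded drift.

**(S)** [7, interior Schauder estimate]. Let $0<\beta<1/3$, and let $|\cdot|_Q$ be the norm of $L^\infty_sC^{\beta,3\beta}_{y,\xi}(Q)$. If $|a|_{Q_1},|B|_{Q_1},|c|_{Q_1}\le M$, then
$$\sum_{j\le2}|\nabla_\xi^jg|_{Q_{1/2}}+\|g\|_{L^\infty_{s,\xi}C_y^{2/3+\beta}(Q_{1/2})}\le C\big(\|g\|_{L^\infty(Q_1)}+|P|_{Q_1}\big).$$
No time regularity of the coefficients is required.

**Moving frames.** Let $X(t)$ be a $C^2$ path and $V=\dot X$. If $\mathcal Lf=0$, then
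$$g(s,y,\xi)=f\big(t,X(t)+r^3y,V(t)+r\xi\big),\qquad t=t_0+r^2s,$$
solves (2.2) with $P=0$ and
$$B=r(nV+\dot V+rn\xi-b),\qquad c=dr^2n.\tag{2.3}$$

**Lemma 4 (Harnack chain).** *Let $f\ge0$ be a smooth solution of $\mathcal Lf=0$ for $t_0-2h<t\le t_0$, and let $1\le1/h\le H$. Suppose that for these times, on the tube $|x-X(t)|\le1/H$,*
$$M^{-1}\le a\le M,\qquad n(1+|V|)+|b|+|\dot V|\le H.$$
*Then, with $C=C(d,M)$,*
$$f(t,X,V)\big|_{t=t_0}\ge e^{-ChH^2}f(t,X,V)\big|_{t=t_0-h}.$$

*Proof.* Take $k=\lceil hH^2/s_0\rceil$ and $r^2=h/(ks_0)$. Then $r\le1/H\le h$, so $|B|\le1$ and $|c|\le d$ in (2.3). Apply (H) at the times $t_0-js_0r^2$ for $0\le j<k$, and note that $k\le2hH^2/s_0$. ∎

## 3. The global a priori bound

Write $\tau=Nt$ and $\kappa=2(q+2)^2$. For a parameter $\ell\ge1$, define
$$S=\exp\big(\ell e^{2q\kappa\tau}\big),\qquad\mathcal E=2qS\log S.$$
Then $\dot S=N\kappa\mathcal E$ and $\mathcal E\ge S\ge e$. Set
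$$\psi_\pm=|v|^{-q}\pm S|v|^{-q-2},\qquad\Psi=e^{1-|v|^2/S}.$$

**Lemma 5 (barriers).** *Let $f$ be a bounded solution of $\mathcal Lf=0$ as in Section 2, with $0\le f(0)\le\Lambda\langle v\rangle^{-q}$. Assume*
$$n\le N,\qquad da+|b|^2/n\le N\mathcal E.\tag{3.1}$$
*Then*
$$0\le f\le\Lambda e^{d\tau}\ \text{ everywhere},\qquad f\le\Lambda e^{d\tau}(\psi_++\Psi)\ \text{ for }|v|^2\ge S.\tag{3.2}$$
*If also $f(0)\ge\lambda|v|^{-q}$ for $|v|^2\ge S(0)$, then*
$$f\ge\lambda e^{-2q\tau}\psi_-\quad\text{for }|v|^2\ge S.\tag{3.3}$$

*Proof.* The first bound follows from comparison. Since $|b\cdot v|\le n|v|^2+|b|^2/(4n)$,
$$-\tfrac14N\mathcal E\le(nv-b)\cdot v\le2N|v|^2+\tfrac14N\mathcal E.$$
For $p\ge d$ we have
$$\mathcal A|v|^{-p}=p\big[(p+2-d)a-(nv-b)\cdot v\big]|v|^{-p-2}.$$
Therefore
$$-pN(2|v|^2+\mathcal E)\,|v|^{-p-2}\le\mathcal A|v|^{-p}\le p(p+2)N\mathcal E\,|v|^{-p-2}.$$
In the region $|v|^2\ge S$, taking $p=q$ and $p=q+2$ gives
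$$\mathcal A\psi_+\le\big[q(q+2)+(q+2)(q+4)\big]N\mathcal E|v|^{-q-2}=\partial_t\psi_+ .$$
Using also $|v|^{-q}=\psi_-+S|v|^{-q-2}$ and $S\le\mathcal E$, we get
$$\mathcal A\psi_-+2qN\psi_-\ge-\big[3q+(q+2)(q+4)\big]N\mathcal E|v|^{-q-2}\ge\partial_t\psi_- .$$
Finally, in the same region,
$$\frac{\mathcal A\Psi}{\Psi}\le N\mathcal E\Big(\frac{4|v|^2}{S^2}+\frac1{2S}\Big)\le\frac{N\kappa\mathcal E|v|^2}{S^2}=\frac{\partial_t\Psi}{\Psi}.$$
So $e^{d\tau}(\psi_++\Psi)$ is a supersolution there, and $e^{-2q\tau}\psi_-$ is a subsolution. On the lateral boundary $|v|^2=S$ we have $\Psi=1$ and $\psi_-=0$. Comparison proves (3.2) and (3.3). ∎

The next lemma shows that these bounds give back (3.1). Put
$$E_f=dT_f+|u_f|^2=\rho_f^{-1}\int|v|^2f\,dv.$$
When $(a,n,b)=\mathsf C[f]$, we have $da+|b|^2/n=\nu E_f$.

**Lemma 6 (closure).** *Let $f$ satisfy (3.2) and $\rho_f>0$. In case (a), assume also (3.3). If $\ell$ is large enough, then*
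$$\nu(\rho_f,T_f)E_f\le N\mathcal E.$$
*In case (a), moreover, $E_f\le\mathcal E$. The threshold for $\ell$ depends only on $d,q,\Lambda$ and, in case (a), on $\lambda$.*

*Proof.* For $|v|^2\ge qS\log S$,
$$e^{-|v|^2/S}\le S^{-q/2}e^{-|v|^2/(2S)}\le C|v|^{-q}.$$
Hence $f\le C\Lambda e^{d\tau}|v|^{-q}$ there. Splitting the energy integral at $|v|^2=A$ gives
$$E_f\le A+C\Lambda e^{d\tau}\rho_f^{-1}A^{1-(q-d)/2}\qquad\text{for all }A\ge qS\log S.\tag{3.4}$$
The exponent of $A$ in the last term is negative.

In case (a), integrating (3.3) over $|v|^2\ge2S$ gives
$$\rho_f\ge c\lambda e^{-2q\tau}S^{-(q-d)/2}.\tag{3.5}$$
With $A=qS\log S\ge S$, we obtain
$$E_f\le qS\log S+C(\Lambda/\lambda)e^{3q\tau}S.$$

In case (b), take $A=qS\log S+\rho_f^{-2/(q-d)}$. Then (3.4) gives
$$E_f\le qS\log S+(1+C\Lambda e^{d\tau})\rho_f^{-2/(q-d)},$$
and hence $\nu E_f/N\le qS\log S+1+C\Lambda e^{d\tau}$.

Since $\log S\ge\ell e^{3q\tau}$, in each case the final bound is at most $2qS\log S=\mathcal E$ once $\ell$ is large. ∎

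### Approximate solutions

Let $f_0^\varepsilon$ be a mollification of $f_0$ at scale $\varepsilon$, plus $\varepsilon e^{-|v|^2}$. After adjusting constants, these data satisfy the hypotheses of Theorem 1 uniformly for small $\varepsilon$. Fix $\ell$ as in Lemma 6, with $e^\ell\ge R^2$ in case (a).

Let $\eta_\varepsilon(t,x)$ be a smooth probability density supported in $(\varepsilon,2\varepsilon)\times B_\varepsilon$. Set $f^\varepsilon(t)=f_0^\varepsilon$ for $t\le0$, and solve
$$\mathcal Lf^\varepsilon=0\quad(t>0),\qquad(a,n,b)=\eta_\varepsilon*\mathsf C[f^\varepsilon].\tag{3.6}$$
Because of the delay, this is a sequence of linear problems with smooth coefficients.

Suppose $f^\varepsilon$ is positive and satisfies the bounds of Lemma 5 up to time $k\varepsilon$. This holds for $k=0$. The coefficients are then defined up to time $(k+1)\varepsilon$. They satisfy (3.1) by Lemma 6, because $da+|b|^2/n$ is convex and $\mathcal E$ is increasing. Lemma 5 now extends the bounds to time $(k+1)\varepsilon$, and positivity persists by Lemma 4.

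Thus $f^\varepsilon$ is global. On each interval $[0,t_1]$, uniformly in $\varepsilon$,
$$f^\varepsilon\le M\langle v\rangle^{-q},\qquad a+n+|b|\le M.\tag{3.7}$$
In case (a), (3.5) shows that (2.1) holds uniformly on $[0,t_1]$.

## 4. Filling the vacuum in case (b)

**Lemma 7.** *For $0<t_*<t_1$ there is $c>0$ such that $\rho_{f^\varepsilon}\ge c$ on $[t_*,t_1]\times\mathbb T^d$ for all small $\varepsilon$. If every point is occupied, this holds also with $t_*=0$.*

*Proof.* We alternate spreading in $v$ and in $x$, following [1, 11]. Let $\mathcal Z$ be the open set of points $(t,x,v)$, $t>0$, having a neighborhood on which $f^\varepsilon\ge c>0$ for all small $\varepsilon$. Let $\mathcal P$ be its projection to $(t,x)$.

*Step 1: $\mathcal Z=\mathcal P\times\mathbb R^d$.* Let $(t_0,x_0,v_0)\in\mathcal Z$ and $v\in\mathbb R^d$. Then (2.1) holds near $(t_0,x_0)$. Hence $a\ge c>0$ on a fixed neighborhood of $(t_0,x_0)$ for small $\varepsilon$.

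For $(t',x',v')$ near $(t_0,x_0,v)$, take the path of constant acceleration with $(X,V)(t')=(x',v')$ and $V(t'-h)=v_0$. Fix $h$ small and then $H$ large. The tube then lies in the region where $a\ge c$, and $f^\varepsilon\ge c$ at the point of the path at time $t'-h$. Lemma 4 gives $(t_0,x_0,v)\in\mathcal Z$.

*Step 2: a barrier that needs no ellipticity.* Lift $x$ to $\mathbb R^d$. For $r,h\le1$, $t_0\le t_1$ and $s=t-t_0\in[0,2h]$, set
$$\phi=1-r^{-2}\big(|x-x_0-sv|^2+h^2|v-v_1|^2\big).$$
Then $(\partial_t+v\cdot\nabla_x)\phi=0$. On $\{\phi\ge0\}$ we have
$$|\nabla_v\phi|\le6h/r,\qquad|\Delta_v\phi|\le10d/r^2,\qquad|v|\le|v_1|+1/h.$$
By (3.7), $|\mathcal A\phi|\le C_1(1+h|v_1|)r^{-2}$ there, with $C_1$ independent of $\varepsilon,r,h,v_1$.

Also $(\partial_t+v\cdot\nabla_x-\mathcal A)f^\varepsilon\ge0$. So if $f^\varepsilon(t_0)\ge\delta$ on $B_r(x_0)\times B_{r/h}(v_1)$, comparison gives
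$$f^\varepsilon\ge\delta\big(\phi-C_1(1+h|v_1|)r^{-2}s\big).\tag{4.1}$$

*Step 3: spreading in $x$.* Suppose $\{t_0\}\times\overline B_r(x_0)\subset\mathcal P$. By Step 1 and compactness, (4.1) applies for every $h$ and $v_1$, with some $\delta>0$. Choose $v_1=(x_1-x_0)/h$ with $|x_1-x_0|\le\sqrt d$. Then $\phi=1$ at $(t_0+h,x_1,v_1)$. Hence
$$(t_0,t_0+c_1r^2)\times\mathbb T^d\subset\mathcal P,\tag{4.2}$$
where $c_1>0$ is uniform in $t_0\le t_1$.

At an occupied point, apply (4.1) with $t_0=0$, $h=1$ and $v_1=v_0$. This shows that $\mathcal P$ contains points with arbitrarily small $t$. Apply (4.2) once, and then repeatedly with $r=1$. We get $\mathcal P=(0,\infty)\times\mathbb T^d$, and compactness gives the first claim.

The application at $t_0=0$ also bounds $\rho_{f^\varepsilon}$ below near $(0,x_0)$. A finite covering of $\mathbb T^d$ gives the second claim. ∎

## 5. Regularity and existence

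Suppose (2.1) holds for $f^\varepsilon$ on $[t_*,t_1]$, uniformly for small $\varepsilon$. We drop the superscript. Because of the delay, the estimates below hold for $t-t_*\ge C\varepsilon$, a restriction that disappears in the limit.

### Second-order estimates

Given $(t_0,x_0,v_0)$, take the path through this point with $\dot V=-\nu V$ if $\sigma=0$, and with $\dot V=0$ if $\sigma=1$. Take
$$r=\tfrac12\min\big(1,\sqrt{t_0-t_*}\big)\langle v_0\rangle^{-\sigma}.$$
The drift in (2.3) is bounded independently of $v_0$. Indeed, $nV+\dot V=0$ when $\sigma=0$, and $r|V|\le1$ when $\sigma=1$. Also $g\le C\langle v_0\rangle^{-q}$ on $Q_1$.

Apply (D), treating $cg$ as a source. Using the sup bound for large increments, we get
$$[f(t,\cdot,v)]_{C^\beta}\le C(t-t_*)^{-3\beta/2}\langle v\rangle^{-q+3\sigma\beta}.$$
Since $3\beta<1$, this is integrable against $\langle v\rangle^2$. So the moments, and hence $a,n,b$, have $C^\beta_x$ seminorms at most $C(t-t_*)^{-3\beta/2}$. The rescaled coefficients therefore satisfy the hypotheses of (S) uniformly. We obtain
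$$|\nabla_v^jf|\le C(t-t_*)^{-j/2}\langle v\rangle^{j\sigma-q},\qquad j=1,2,\tag{5.1}$$
together with local Hölder bounds for $\nabla_v^2f$ in $(x,v)$.

### Passage to the limit

By (D), a diagonal subsequence of $f^\varepsilon$ converges locally uniformly for $t>0$. By interpolation, so do the first two $v$-derivatives. The moments converge by domination, so the coefficients converge to $\mathsf C[f]$. Thus the limit solves (FP) classically for $t>0$.

By (3.7), $|\frac d{dt}\iint f^\varepsilon\varphi|\le C_\varphi$ for each test function $\varphi(x,v)$. Hence the initial datum is attained. Testing with $\chi_K(v)(1,v,|v|^2)$ and letting $K\to\infty$ gives the conservation laws. Assertion 1 of Theorem 1 follows from (3.2), (3.5), $E_f\le\mathcal E$ and $\rho_f\le C\|f\|_\infty T_f^{d/2}$.

### Higher regularity

We use increments, as in [1, 13], and work with the smooth functions $f^\varepsilon$. For a time interval $I$, let
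$$\|g\|_{p,I}=\sup_{t\in I,\ v_0}\langle v_0\rangle^p\|g(t)\|_{C^{\beta,3\beta}_{x,v}(\mathbb T^d\times B_1(v_0))}.$$
Let $I=[t',t_1]$ and $I'=[t'',t_1]$, with $t_*<t'<t''$. In the frames above, (S) gives, for smooth $g$,
$$\sum_{j\le2}\|\nabla_v^jg\|_{p-3\sigma,I'}+\sup_{t\in I',\,v}\langle v\rangle^{p-3\sigma}\|g(t,\cdot,v)\|_{C^{2/3+\beta}}\le C\Big(\sup_{t\in I,\,x,\,v}\langle v\rangle^p|g|+\|\mathcal Lg\|_{p,I}\Big).\tag{5.2}$$

Call $g$ *good* if the left side is bounded uniformly for small $\varepsilon$, for every $t''>t_*$. For constant $\nu$ we require this with $p=q$. In the second case of assertion 3 we require it for every $p$. There, Section 3 applies with every exponent $p\ge q$, so a finite loss of weights is harmless. In both cases $f$ is good.

Below, a factor $v$ appears in $\mathcal Lg$ only when a derivative or an increment falls on $n$. So no weight is lost when $\nu$ is constant.

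Suppose $\partial_x^if$ is good for $|i|\le k$. Then the coefficients are bounded in $C_x^{k+2/3+\beta}$. Let $D_z$ denote the increment by $z$ in $x$. For $|i|=k$ and $|z|\le1$, set
$$g=|z|^{-2/3}D_z\partial_x^if.$$
It satisfies the weighted sup bound. By the Leibniz rule, $\mathcal Lg$ is a sum of products in which $|z|^{-2/3}D_z$ falls on one of two kinds of factor:

- a derivative of a coefficient of order at most $k$, in which case the result is bounded in $C_x^\beta$;
- a function $\nabla_v^j\partial_x^{i'}f$ with $j\le2$ and $|i'|<k$, in which case the result is controlled by the induction hypothesis.

So $g$ is good uniformly in $z$, by (5.2). In particular,
$$|D_zD_z\partial_x^if|\le C|z|^{4/3+\beta}\langle v\rangle^{-p}.$$
By the second-difference characterization of Hölder spaces, $\partial_x^if$ is bounded in $C_x^{4/3+\beta}$ with this weight. The coefficients are then bounded in $C_x^{k+1+\beta}$, and (5.2) shows that the $x$-derivatives of order $k+1$ are good.

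For $v$-derivatives, use
$$\mathcal L\partial_{v_j}g=\partial_{v_j}\mathcal Lg-\partial_{x_j}g+n\partial_{v_j}g.$$
With (5.2), induction on $|l|$ and then on $|i|$ shows that every $\partial_x^i\partial_v^lf$ is good. These bounds pass to the limit. When all weights are available, the equation then gives all time derivatives. This proves assertion 3.

## 6. Uniqueness

Put $m=\langle v\rangle^{q+2-\sigma}$ and $\|w\|_m^2=\iint mw^2\,dx\,dv$.

**Lemma 8 (energy).** *Let $a,a^{-1},n,b$ be bounded and measurable, with $a>0$. Let $w$ solve $\mathcal Lw=\nabla_v\cdot G$ in distributions on $[0,t_1]$ with datum $w_0$. Assume $|w|\le C\langle v\rangle^{-q}$, and that $\nabla_vw$ and $G$ are square integrable on bounded sets. Then, for $t\le t_1$,*
$$\operatorname*{ess\,sup}_{(0,t)}\|w\|_m^2+\int_0^t\|\nabla_vw\|_m^2\le C\Big(\|w_0\|_m^2+\int_0^t\|G\|_m^2\Big).$$

*Proof.* Let $F=a\nabla_vw+(nv-b)w+G$ and $m_K=m\chi_K^2$. Mollify the equation $(\partial_t+v\cdot\nabla_x)w=\nabla_v\cdot F$ in $x$, apply the usual energy identity, and remove the mollification. For a.e. $t$ this gives
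$$\iint m_K\big(w(t)^2-w_0^2\big)=-2\int_0^t\!\!\iint F\cdot\nabla_v(m_Kw).$$
We have $|\nabla m_K|\le Cm\chi_K\langle v\rangle^{-1}$. After integration by parts, the drift contributes
$$w^2\big(dn\,m_K-(nv-b)\cdot\nabla m_K\big)\le Cmw^2.$$
By Young's inequality, the other terms contribute at most
$$-\tfrac a2m_K|\nabla_vw|^2+Cm(w^2+|G|^2).$$
Let $K\to\infty$ and apply Grönwall's lemma. ∎

The next estimate uses a time lag, in the spirit of Bouchut–Desvillettes [2]. What matters is that the power of $t$ exceeds $1$.

**Lemma 9 (short-time averaging).** *Let $(\partial_t+v\cdot\nabla_x)w=\nabla_v\cdot F$ on $(0,t)$, with $t\le1$ and $w(0)=0$. Let $\varphi\in C^1_c(B_{2K})$ with $K\ge1$. Then*
$$\Big\|\int w\varphi\,dv\Big\|^2_{L^2((0,t)\times\mathbb T^d)}\le CK^d\|\varphi\|_{C^1}^2\,t^{4/3}\big(\|w\|^2+\|\nabla_vw\|^2+\|F\|^2\big),$$
*where the norms on the right are those of $L^2((0,t)\times\mathbb T^d\times\mathbb R^d)$.*

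*Proof.* Normalize $\|\varphi\|_{C^1}=1$. Extend $w$ and $F$ by zero to negative times, and take Fourier coefficients in $x$, indexed by $k\in2\pi\mathbb Z^d$. With $h=\min(t,|k|^{-3/5})$, Duhamel's formula gives
$$\int w_k(s)\varphi\,dv=\int w_k(s-h)e^{-ihk\cdot v}\varphi\,dv-\int_0^h\!\!\int e^{-irk\cdot v}F_k(s-r)\cdot(\nabla\varphi-irk\varphi)\,dv\,dr .$$
We bound the square of the $L^2(0,t)$ norm of each term.

The first term vanishes if $h=t$. Otherwise, integration by parts in $v$ gives the bound
$$CK^d(h|k|)^{-2}\big(\|w_k\|^2+\|\nabla_vw_k\|^2\big),$$
and $(h|k|)^{-2}=h^{4/3}\le t^{4/3}$.

The term with $\nabla\varphi$ is bounded by $CK^dh^2\|F_k\|^2$.

For the last term, let $\Phi$ be supported in $B_{2K}$ and $k\neq0$. Plancherel in the direction of $k$ and Cauchy–Schwarz in the other directions give
$$\int_{\mathbb R}|\widehat\Phi(rk)|^2dr\le CK^{d-1}|k|^{-1}\|\Phi\|_{L^2}^2.$$
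Apply Cauchy–Schwarz in $r$ and substitute $s'=s-r$. The last term is then bounded by
$$h^3|k|^2\int_0^t\!\!\int_{\mathbb R}\big|\widehat{\varphi F_k(s')}(rk)\big|^2dr\,ds'\le CK^{d-1}h^3|k|\,\|F_k\|^2.$$
Since $h^3|k|\le h^{4/3}\le t^{4/3}$, summing over $k$ finishes the proof. ∎

**Proof of assertion 2 of Theorem 1.** Our solution $f$ satisfies (2.1) and (5.1) with $t_*=0$. Apply Lemma 8 on $[\delta,t_1]$ and let $\delta\to0$. This gives $\int_0^{t_1}\|\nabla_vf\|_m^2<\infty$, so $f$ is a non-vacuum solution.

Let $\tilde f$ be another one with the same datum, and put
$$w=\tilde f-f,\qquad\mu(t,x)=\Big|\int(1,v,|v|^2)w\,dv\Big|.$$
Let $\mathcal L$ have coefficients $\mathsf C[\tilde f]$, and write $(a',n',b')=\mathsf C[\tilde f]-\mathsf C[f]$. These differences are $O(\mu)$, and
$$\mathcal Lw=\nabla_v\cdot G,\qquad G=a'\nabla_vf+(n'v-b')f.$$
Since $n'=0$ when $\sigma=0$, we have $|G|\le C\mu\,(|\nabla_vf|+\langle v\rangle^{\sigma-q})$.

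Put $\omega=q-d-2-\sigma>0$, and note that
$$m\langle v\rangle^{2\sigma-2q}=m^{-1}\langle v\rangle^4=\langle v\rangle^{-d-\omega}.$$
As $\mu$ is bounded, $J(t):=\int_0^t\|G\|_m^2$ is finite. By (5.1),
$$J(t)\le C\int_0^t\|\mu(s)\|_{L^2_x}^2\,\frac{ds}s.\tag{6.1}$$
By Lemma 8, with $F$ as in its proof,
$$\operatorname*{ess\,sup}_{(0,t)}\|w\|_m^2+\int_0^t\big(\|\nabla_vw\|_m^2+\|F\|_{L^2}^2\big)\le CJ(t).\tag{6.2}$$

Split the moments defining $\mu$ using $\chi_K$. Apply Lemma 9 to the inner part and Cauchy–Schwarz to the outer part. For $t\le\min(1,t_1)$, this gives
$$\int_0^t\|\mu\|_{L^2_x}^2\le C\big(K^{d+4}t^{4/3}+K^{-\omega}t\big)J(t)\le Ct^{1+\gamma}J(t),$$
where we chose $K=t^{-1/(3(d+4+\omega))}$ and $\gamma=\omega/(3(d+4+\omega))$.

Now split the integral in (6.1) dyadically. Since $J$ is nondecreasing,
$$J(t)\le C\sum_{j\ge0}(2^{-j}t)^\gamma J(t)\le Ct^\gamma J(t).$$
Hence $J=0$ and $w=0$ on some interval $[0,t_2]$ with $t_2>0$. For $t\ge t_2$, (6.1) and (6.2) give
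$$\|w(t)\|_m^2\le Ct_2^{-1}\int_{t_2}^t\|w\|_m^2.$$
So $w=0$ on $[0,t_1]$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** For $N\ge1$, the frequency $\min(\rho^\alpha,N)$ satisfies (b). Let $f_N$ be the corresponding global solution. The bound (3.2) depends on $N$ only through $\tau=Nt$. Hence $\rho_{f_N}\le C$ on $[0,1/N]$, with $C$ independent of $N$. For large $N$, $f_N$ therefore solves the original equation on that interval.

Any non-vacuum solution on a compact interval has bounded density, so it equals $f_N$ for large $N$. This gives uniqueness and classical regularity.

Finally, suppose $t^*<\infty$ and $\rho_f$ is bounded on $[0,t^*)$. Then $f=f_N$ there for a single $N$. The function $f_N(t^*)$ is an admissible datum, so the solution extends past $t^*$. This contradicts maximality. ∎

## 7. Proof of Theorem 3

**Step 1: data between two Maxwellians.** Use the scheme (3.6) with $\mathsf C[f]=(1,1,u_f)$. After adjusting constants,
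$$\lambda e^{-\Theta|v|^2}\le f_0^\varepsilon\le\Lambda e^{-\theta|v|^2},\qquad\theta\le\tfrac14,\quad\Theta\ge1.$$
For $k>0$,
$$e^{k|v|^2}(\mathcal A+d)e^{-k|v|^2}=(4k^2-2k)|v|^2+2k\,b\cdot v+d-2dk.$$
This is at most $|b|^2+d$ for $k=\theta$, and at least $-|b|^2-2d\Theta$ for $k=\Theta$. So if $\Gamma(0)=0$ and $|b|^2\le\dot\Gamma-2d\Theta$, comparison gives
$$\lambda e^{-\Gamma-\Theta|v|^2}\le f^\varepsilon\le\Lambda e^{\Gamma-\theta|v|^2}.$$
Jensen's inequality gives
$$e^{k|u_f|^2}\le\rho_f^{-1}\int e^{k|v|^2}f\,dv.\tag{7.1}$$
With $k=\theta/2$, this yields $|u_{f^\varepsilon}|^2\le C_2(1+\Gamma)$, where $C_2$ depends only on $d,\lambda,\Lambda,\theta,\Theta$.

Define $\Gamma$ by $\dot\Gamma=C_2(1+\Gamma)+2d\Theta$. The induction of Section 3 then closes for all time. Sections 5 and 6 apply with $\sigma=0$ and any $q>d+2$. They give a unique non-vacuum solution, smooth for $t>0$.

**Step 2: general data.** Let $f$ be the solution from Step 1 with datum $f_0+j^{-1}e^{-|v|^2}$. We prove bounds on $(0,t_1]$ that do not depend on $j$.

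The mass is bounded above and below, and $f\le C$. For $\zeta\in\mathbb R^d$,
$$\int\zeta\cdot(v-u_f)\,e^{\zeta\cdot v}f\,dv=\int\zeta\cdot(v-u_f)\big(e^{\zeta\cdot v}-e^{\zeta\cdot u_f}\big)f\,dv\ge0.$$
Hence $Z_\zeta=\iint e^{\zeta\cdot v}f$ satisfies $\dot Z_\zeta\le|\zeta|^2Z_\zeta$, and so $Z_\zeta\le Ce^{C|\zeta|^2}$. Integrating against a narrow Gaussian in $\zeta$ gives, for some $c_0>0$,
$$\iint e^{c_0|v|^2}f(t)\,dx\,dv\le C.\tag{7.2}$$
In particular, at every positive time there is a point with $|v|\le C$ at which $f\ge1/C$.

Let $U(t)=\|u_f(t)\|_\infty$. Fix $\delta\le\min(1/4,1/t_1)$ and $t\in(0,t_1]$. Put
$$h=\delta t,\qquad\bar U=\sup_{[t/2,t]}U,\qquad H=\bar U+C_3h^{-2},$$
where $C_3$ is large. The constants in (7.3) and (7.4) below do not depend on $\delta$.

Take a point as above at time $t-h$. Join it to any $(t,x,v)$ with $|v|\le1$ by a cubic path. On $[t-2h,t]$ this path satisfies $|V|+|\dot V|\le Ch^{-2}$. Lemma 4 gives
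$$\rho_f(t,x)\ge e^{-ChH^2}.\tag{7.3}$$

Next apply (D) to $e^{-dt}f$, with $r=1/H$ and the path through $(t,x,v)$ with $\dot V=-V$. All velocities in this cylinder have modulus at least $|v|-1$. By (7.2) and $f\le C$, the rescaled function satisfies $\|g\|_{L^2(Q_1)}^2\le CH^{4d}e^{-c_0|v|^2/2}$. Therefore
$$f(t,x,v)\le CH^{2d}e^{-c_0|v|^2/4}.\tag{7.4}$$

Insert (7.3) and (7.4) into (7.1) with $k=c_0/8$. Since $1\le H\le hH^2$,
$$U(t)^2\le ChH^2\le C\big(h\bar U^2+h^{-3}\big).$$
The quantity $\mathcal U=\sup_{(0,t_1]}t^3U(t)^2$ is finite by Step 1. It therefore satisfies
$$\mathcal U\le8C\delta t_1\,\mathcal U+C\delta^{-3}.$$
Fixing $\delta$ small gives $U(t)\le Ct^{-3/2}$. Then (7.3) gives $\rho_f\ge e^{-C/t^3}$.

By these bounds and (7.4), condition (2.1) holds on every $[t_*,t_1]$ with $t_*>0$, for every $q$, uniformly in $j$. Section 5, now without delay, gives a subsequence converging to a smooth global solution. The initial datum is attained because
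$$\Big|\frac d{dt}\iint f\varphi\Big|\le C_\varphi\iint(1+|v|)f\le C$$
for each test function $\varphi$, where we used $\rho_f|u_f|\le\int|v|f\,dv$. ∎
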